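\documentclass[11pt]{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{tikz}
\newcommand{\opt}{\mathrm{opt}}

\begin{document}

\title{Metric TSP is Hard to Approximate within $52/51$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
How well the metric Traveling Salesman Problem can be approximated is a
central open question. The strongest hardness bound so far is
$\frac{111}{110}$, obtained by Nagda, Raghavan and Thakurta with a gadget found
by computer search. We raise the bound to $\frac{52}{51}$, which more than
doubles its distance from $1$. The main tool is a new kind of amplifier, which
has to protect only the occurrences of a variable that lie in violated
equations. The reduction is deterministic and starts from H{\aa}stad's theorem
on linear equations, and the whole proof can be checked by hand.
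\end{abstract}

\section{Introduction}

In the metric Traveling Salesman Problem (TSP) we look for a shortest closed
route through a finite metric space. The ratio $\frac32$ of Christofides
\cite{C76} stood for more than forty years, until Karlin, Klein and Oveis
Gharan \cite{KKO} lowered it by a very small constant. More is known for
metrics that come from unweighted graphs, see for instance \cite{SV,GST}.

The known lower bounds are much closer to $1$. Papadimitriou and Yannakakis
\cite{PY} proved that the problem is MAXSNP-hard, and Engebretsen \cite{E03}
gave the first explicit constant, $\frac{5381}{5380}$. Papadimitriou and Vempala
\cite{PV} reached $\frac{220}{219}$. Lampis \cite{L12} obtained
$\frac{185}{184}$ by a modular reduction through a constraint satisfaction
problem (CSP) with bounded occurrences, and later work has kept this plan.
Karpinski, Lampis and Schmied \cite{KLS} proved $\frac{123}{122}$ with bi-wheel
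amplifiers, and Chleb\'ik and Chleb\'ikov\'a \cite{CC} proved $\frac{117}{116}$
with weighted amplifiers. The best bound we are aware of is $\frac{111}{110}$,
by Nagda, Raghavan and Thakurta \cite{NRT}, who used AlphaEvolve to find a
better gadget for equations of size three.

\textbf{Overview}: We also start from H{\aa}stad's theorem \cite{H01} and go
through an intermediate CSP. In such reductions most of the length of a tour is
spent on the amplifiers, which keep the occurrences of a variable consistent.
In \cite{KLS}, for example, they account for $45$ of the $61$ units paid per
equation. We make them cheaper in two ways.

First, we ask less of them. An ordinary amplifier charges for every occurrence
that disagrees with the majority. However, a dissenting occurrence is only
useful if it lies in an equation that the majority assignment violates. We show
that, up to a negligible error, at most half of the equations of each variable
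are of this kind. Now repeat every equation many times. The copies of an
equation are violated together, so the possible sets of useful occurrences are
very few, and a random amplifier can protect all of these sets at once.

Second, we measure the amplifier by what a tour really pays. The basic gadget
of \cite{L12,KLS} consists of two cities joined by two forced edges. If all its
weights are set to $1$, it behaves as a vertex of degree four that enforces even
parity, costs $3$ when its four edges agree, and costs at least $4$ otherwise.
We therefore count inconsistent vertices rather than cut edges, and only for
labelings that satisfy the parity conditions. Parity also gives a very simple
gadget for the equations, namely a triangle. Altogether we pay $25.5$ units per
equation, and one more for a violated equation.

Several ingredients are taken from earlier work. Forced edges, the central
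vertex and the two-city gadget are used in \cite{L12,KLS}, and the idea that
the edges between gadgets can carry consistency constraints at no extra cost is
from \cite{KLS}. Building an amplifier from a cycle and random edges, and
analyzing it by a union bound, is due to Berman and Karpinski \cite{BK01}.
Expansion properties tailored to TSP appear already in \cite{PV}.

The construction of Section \ref{sec:construction} and Lemmata \ref{lem:easy}
and \ref{lem:hard} lead to our main result.

\begin{theorem}\label{thm:main}
For every $\delta>0$ it is NP-hard to approximate metric TSP within a factor of
$\frac{52}{51}-\delta$.
\end{theorem}

Since symmetric instances are a special case, this also improves the bound
$\frac{75}{74}$ of \cite{KLS} for the asymmetric TSP.

\section{Preliminaries}

Our graphs are undirected and may have parallel edges. Two parallel edges count
as a cycle of length two. We write $\oplus$ for addition modulo $2$ and $r_+$
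for $\max\{r,0\}$.

Let $G(V,E)$ be a connected graph with positive edge weights $w$. A \emph{tour}
is a multi-set $T$ of edges such that $(V,T)$ is connected and all its degrees
are even. Its cost $w(T)$ counts each edge with its multiplicity. The minimum
cost $\opt(G)$ of a tour is the optimum of the TSP in the shortest-path metric
of $G$. We will often use the fact that, for any set of vertices, the number of
edges of a tour that leave the set is even.

\subsection{Forced edges}

Suppose that the edges of a set $F\subseteq E$ are declared \emph{forced}, and
let $\opt_F(G)$ be the minimum cost of a tour that uses each of them at least
once. Let $G_p$ be obtained by replacing each $e\in F$ by a path of $p$ edges of
weight $w(e)/p$.

\begin{lemma}[\cite{L12}]\label{lem:forced}
$\opt(G_p)\le\opt_F(G)\le\opt(G_p)+2w(F)/p$.
\end{lemma}

\begin{proof}
The first inequality is clear. A tour of $G_p$ misses at most one edge of each
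path, because it is connected. Add two copies of every missed edge, at a total
cost of at most $2w(F)/p$. The multiplicities along a path are now positive and
have the same parity. Removing pairs of copies we can make them all $1$ or all
$2$, which gives a tour of $G$ that uses all of $F$. \qed
\end{proof}

\section{Intermediate CSPs}

In this section we turn a system of linear equations into a labeling problem on
the edges of a graph. Our starting point is H{\aa}stad's theorem, in the
bounded-occurrence form that is also used in \cite{L12,KLS}.

\begin{theorem}[\cite{H01}]\label{thm:hastad}
For every $\epsilon>0$ there is a constant $B$ for which the following is
NP-hard. We are given $m$ linear equations modulo $2$, each on three distinct
variables, with every variable in at most $B$ equations. We must distinguish the
\emph{yes case}, where some assignment violates at most $\epsilon m$ equations,
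from the \emph{no case}, where every assignment violates at least
$(\frac12-\epsilon)m$ equations.
\end{theorem}

Fix a small $\epsilon>0$. Take such a system and write each equation twice.
Call the result $I_1$, and from now on let $m$ be its number of equations. Each
variable $x$ appears in an even number $d_x$ of equations, $2\le d_x\le 2B$,
and $\sum_x d_x=3m$.

\subsection{Violated Equations are Spread Out}

We first show that in the no case the violated equations cannot be concentrated
on some of the variables.

\begin{lemma}\label{lem:spread}
Suppose that $I_1$ is in the no case. Fix any assignment, and let $v_x$ be the
number of violated equations that contain $x$. Then
$\sum_x (v_x-d_x/2)_+\le 9\epsilon m$.
\end{lemma}

\begin{proof}
Let $\Phi(\xi)$ be the sum of $(-1)^b\xi_{x_1}\xi_{x_2}\xi_{x_3}$ over all
equations $x_1\oplus x_2\oplus x_3=b$. If $a$ is an assignment and
$\xi_x=(-1)^{a_x}$, then $\Phi(\xi)$ is the number of satisfied equations minus
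the number of violated ones, so $\Phi(\xi)\le2\epsilon m$. The polynomial
$\Phi$ is odd and multilinear. Hence $|\Phi(\xi)|\le 2\epsilon m$ whenever all
coordinates of $\xi$ are in $[-1,1]$.

Let $\xi$ encode the given assignment and let $S=\{x: v_x>d_x/2\}$. Let $g(t)$
be the value of $\Phi$ after the coordinates in $S$ are multiplied by $t$. This
is a polynomial of degree at most $3$, with $|g|\le2\epsilon m$ on $[-1,1]$ and
$g'(1)=\sum_{x\in S}(d_x-2v_x)$. By A.~A.~Markov's inequality, a polynomial of
degree at most $k$ satisfies $\max|g'|\le k^2\max|g|$ on $[-1,1]$. Thus
$|g'(1)|\le18\epsilon m$, as required. \qed
\end{proof}

\subsection{Amplifiers for Half of the Occurrences}

Let $n$ be a multiple of $4$. A \emph{wheel} has $n$ vertices called
\emph{contacts} and $3n/2$ vertices called \emph{checkers}. The checkers form a
cycle, the \emph{rim}. There are $3n$ further edges, the \emph{spokes}, each
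joining a contact to a checker. Every contact has three spokes and every
checker has two. Finally, every contact has one dangling edge, its \emph{port}.
Counting the ports as edges, all degrees are four.

A labeling of the edges by $0$ and $1$ is \emph{even} if every vertex is
incident to an even number of edges labeled $1$. A vertex is \emph{mixed} if its
four edges do not all have the same label. Complementing all labels preserves
both evenness and the set of mixed vertices.

\begin{theorem}\label{thm:amp}
Let $\epsilon>0$, an integer $L$ and an even integer $d\ge2$ be given. For every
sufficiently large multiple $N$ of $4$ there is a wheel with $n=dN$ contacts,
whose ports are partitioned into $d$ \emph{bundles} of size $N$, with the
following properties.
\begin{enumerate}
\item[(a)] Consider an even labeling with $c$ mixed vertices, in which at most
$n/2$ ports are labeled $1$. Then every union of at most $d/2$ bundles contains
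at most $c+\epsilon n$ ports labeled $1$.
\item[(b)] The wheel has at most $\epsilon n$ cycles of length at most $L$.
\end{enumerate}
\end{theorem}

The proof is a union bound. We isolate the only computation that it needs.

\begin{lemma}\label{lem:numbers}
For every $\alpha\in(0,1]$ there are $z\in(0,\frac1{10}]$ and $\mu\in[0,1]$
such that, with $Z_0=1+3z\alpha^2$ and $Z_1=3z\alpha+\alpha^3$,
\begin{equation}\label{eq:main}
(1+3z)^3\,(Z_0+z^{\mu-1}Z_1)\,(z^{-\mu}Z_0+Z_1)\le(1+\alpha)^6 .
\end{equation}
\end{lemma}

\begin{proof}
For $\alpha\le\frac34$ take $z=\alpha/10$ and $\mu=0$. The left side of
(\ref{eq:main}) is
\[
(1+0.3\alpha)^3\,(1+3\alpha+10\alpha^2+0.3\alpha^3)\,(1+0.3\alpha^2+1.3\alpha^3).
\]
Subtracting it from the right side gives exactly
\begin{align*}
D(\alpha)={}&2.1\alpha+1.73\alpha^2+7.393\alpha^3+2.988\alpha^4-14.2531\alpha^5\\
&-13.1015\alpha^6-4.0716\alpha^7-0.45873\alpha^8-0.01053\alpha^9 .
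\end{align*}
The signs of the coefficients show that $D(\alpha)/\alpha^5$ is decreasing for
$\alpha>0$, so it is enough to check $\alpha=\frac34$. There the left side of
(\ref{eq:main}) is less than $1.839\cdot9.002\cdot1.718<28.5$, and the right
side is $(7/4)^6>28.7$.

For $\alpha>\frac34$ take $z=\frac1{16}$ and $\mu=\frac12$, and put
$\theta=\frac{1-\alpha}{1+\alpha}\in[0,\frac17]$. Then
\[
\frac{Z_0+Z_1}{(1+\alpha)^3}=\frac{19+45\theta^2}{64},\qquad
\frac{Z_0-Z_1}{(1+\alpha)^3}=\frac{\theta(45+19\theta^2)}{64}\ge\frac{45\theta}{64}.
\]
We have $4(Z_0+4Z_1)(4Z_0+Z_1)=25(Z_0+Z_1)^2-9(Z_0-Z_1)^2$. Therefore the left
side of (\ref{eq:main}) divided by the right side is at most
\[
\Big(\frac{19}{16}\Big)^3\cdot\frac{9025+24525\,\theta^2+50625\,\theta^4}{16384}
<\frac{1.675\cdot9547}{16384}<1 .
\]
This proves (\ref{eq:main}) in both ranges. \qed
\end{proof}

\begin{proof}[Theorem \ref{thm:amp}]
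Fix the rim and the bundles. Give each contact three slots and each checker two
slots, and form the spokes by a uniformly random bijection between the $3n$
contact slots and the $3n$ checker slots. We show that each property fails with
probability tending to $0$ as $N\to\infty$.

For (a) it suffices to consider unions $J$ of exactly $d/2$ bundles. Given an
even labeling with $c$ mixed vertices, let $A$ be the number of ports in $J$
labeled $1$, and let $A'$ be the number of ports outside $J$ labeled $0$. Call
the labeling \emph{bad for $J$} if $\min\{A,A'\}>c+\epsilon n$. The total number
of ports labeled $1$ is $A+n/2-A'$, and if this is at most $n/2$ then
$A\le A'$. So if (a) fails, some labeling is bad for some $J$. Complementing
both the labeling and $J$ exchanges $A$ and $A'$. We may therefore assume that
the number $\ell$ of spokes labeled $1$ is at most $3n/2$. Also $\ell\ge1$,
since otherwise all ports are labeled $0$.

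Fix $J$ and $\ell$. Put $\alpha=\ell/(3n-\ell)\in(0,1]$, and take $z$ and $\mu$
from Lemma \ref{lem:numbers}. A \emph{candidate} is a labeling of the slots, the
ports and the rim edges that is even at every vertex and has $\ell$ ones on the
contact slots and $\ell$ ones on the checker slots. The numbers $c,A,A'$ of a
candidate do not depend on the bijection. The candidate is a labeling of the
random wheel when the bijection maps ones to ones, which has probability
\[
\binom{3n}{\ell}^{-1}\le(3n+1)\,\frac{\alpha^\ell}{(1+\alpha)^{3n}} .
\]
The inequality holds because $\binom{3n}{\ell}\alpha^\ell$ is the largest term
in the expansion of $(1+\alpha)^{3n}$. A bad candidate has
$z^{c+\epsilon n-(1-\mu)A-\mu A'}\ge1$, since the exponent is negative. Hence
the expected number of labelings with this $\ell$ that are bad for $J$ is at
most
\begin{equation}\label{eq:sum}
\frac{(3n+1)\,z^{\epsilon n}}{(1+\alpha)^{3n}}
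\sum_{\text{candidates}}\alpha^{\ell}\,z^{c-(1-\mu)A-\mu A'} .
\end{equation}

To bound the sum, distribute $\alpha^\ell$ by giving a factor $\alpha$ to every
contact slot labeled $1$, and then drop the requirements on the number of ones.
The sum now factors over the rim and the individual contacts.

For the rim, choose the label of one rim edge and walk around the cycle. Given
the label of its incoming edge, a checker has four even completions, of which
three are mixed. So the checkers contribute at most $2(1+3z)^{3n/2}$.

At a contact whose port is labeled $0$, either no slot is labeled $1$, or two
are and the contact is mixed. These choices have total weight
$1+3z\alpha^2=Z_0$. If the port is labeled $1$, either one slot is labeled $1$
and the contact is mixed, or all three are. These choices have total weight
$3z\alpha+\alpha^3=Z_1$. Including the factors for $A$ and $A'$, a contact whose
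port is in $J$ contributes $Z_0+z^{\mu-1}Z_1$, and any other contact contributes
$z^{-\mu}Z_0+Z_1$. There are $n/2$ contacts of each kind.

By (\ref{eq:main}) the sum in (\ref{eq:sum}) is thus at most
$2(1+\alpha)^{3n}$, and (\ref{eq:sum}) is at most $2(3n+1)10^{-\epsilon n}$.
There are at most $2^d\cdot 3n/2$ choices of $J$ and $\ell$, so (a) fails with
probability $o(1)$.

For (b), let $n>L$, so that the rim is longer than $L$. A cycle of length at
most $L$ then consists of $t$ contacts, $2t$ spokes and $t$ arcs of the rim, for
some $1\le t\le L/2$. An arc may be a single checker. There are at most $(6n)^t$
ways to choose the contacts in order together with the slots that they use, and
at most $(12Ln)^t$ ways to choose the arcs in order together with their end
slots. The $2t$ prescribed spokes are all present with probability at most
$n^{-2t}$. So the expected number of such cycles is at most
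$\sum_{t\le L}(72L)^t$, which does not depend on $n$. Hence (b) also fails with
probability $o(1)$. \qed
\end{proof}

The TSP gadgets will need the four edges at each vertex to be split into two
pairs. The classical argument of Petersen provides such a split.

\begin{lemma}\label{lem:signs}
The edges of a wheel from Theorem \ref{thm:amp} can be given \emph{signs}
$\sigma(e)\in\{0,1\}$ so that every vertex has two edges of each sign and every
bundle has $N/2$ ports of each sign.
\end{lemma}

\begin{proof}
Pair up the ports inside each bundle, and let the two ports of each pair end at
a new common vertex. The resulting graph is connected and has even degrees. Its
number of edges, $11n/2$, is even. Assign the signs alternately along an Euler
circuit. \qed
\end{proof}

\subsection{The Labeling Problem}

Put $L=\lceil 9/\epsilon\rceil$ and $K=2\cdot4^{L+1}$. Choose a multiple $N$ of
$4$ such that $N\ge6K/\epsilon$ and Theorem \ref{thm:amp} applies to every even
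$d\le2B$. These numbers depend only on $\epsilon$, so the wheels and their signs
can be found by exhaustive search in constant time. For each variable $x$ take
a separate wheel $W_x$ with $d_x$ bundles, one for each equation containing $x$.

For each equation $x_1\oplus x_2\oplus x_3=b$ we arrange the ports of its three
bundles into $N$ \emph{triples}, each with one port from every bundle. For each
of the four sign patterns with $\sigma_1\oplus\sigma_2\oplus\sigma_3=b$ we form
$N/4$ triples with that pattern. By Lemma \ref{lem:signs} this uses every port
exactly once. Let $M=Nm$. In total there are $M$ triples, $3M$ contacts and
$9M/2$ checkers. Let $H$ be the graph obtained from the wheels by adding a
vertex for each triple, at which its three ports end.

We still have some freedom in forming the triples, and we use it to avoid short
cycles.

\begin{lemma}\label{lem:cycles}
The triples can be chosen in polynomial time so that every family of
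vertex-disjoint cycles in $H$ has at most $5\epsilon M$ members.
\end{lemma}

\begin{proof}
A \emph{pool} is the set of ports of one sign in one bundle, so there are $6m$
pools. We form the triples one at a time, each from its three prescribed pools.
If possible, we pick unused ports whose contacts are at pairwise distance more
than $L$ in the graph built so far. Otherwise we pick any unused ports and call
the triple \emph{exceptional}. All degrees are at most four, so a ball of radius
$L$ has at most $K/2$ vertices. A triple can therefore be exceptional only if
one of its pools has at most $K$ unused ports left. It follows that at most
$6Km\le\epsilon M$ triples are exceptional.

Consider a family of vertex-disjoint cycles. Since $H$ has $17M/2$ vertices, at
most $\epsilon M$ of the cycles are longer than $L$. By Theorem
\ref{thm:amp}(b), at most $3\epsilon M$ of the others lie inside a wheel. On
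each remaining cycle, the triple that was formed last is exceptional, so at most
$\epsilon M$ cycles remain. \qed
\end{proof}

We can now define the intermediate instance $I_2$. A \emph{solution} is an even
labeling of every wheel. A triple of the equation $x_1\oplus x_2\oplus x_3=b$ is
\emph{violated} if the labels of its ports do not add up to $b$ modulo $2$. The
\emph{cost} of a solution is the number of mixed wheel vertices plus the number
of violated triples.

An assignment $a$ that violates $k$ equations of $I_1$ gives a solution of cost
$Nk$: label all edges of $W_x$ by $a_x$. In the no case, other solutions cannot
do much better.

\begin{lemma}\label{lem:csp}
If $I_1$ is in the no case, then every solution of $I_2$ has cost at least
$(\frac12-13\epsilon)M$.
\end{lemma}

\begin{proof}
Fix a solution, and let $c_x$ be its number of mixed vertices in $W_x$. Let
$a_x$ be a most frequent label among the ports of $W_x$, and say that a port of
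$W_x$ \emph{dissents} if its label is not $a_x$. Let $U$ be the set of equations
of $I_1$ violated by the assignment $a$, and let $v_x$ be the number of those
that contain $x$.

Apply Theorem \ref{thm:amp}(a) to the labeling of $W_x$, complemented if
$a_x=1$, and to $\min\{v_x,d_x/2\}$ of the bundles that belong to equations in
$U$. It follows that all $v_x$ such bundles together contain at most
\[
c_x+\epsilon d_xN+N(v_x-d_x/2)_+
\]
dissenting ports. Summing over $x$ and using Lemma \ref{lem:spread}, the
bundles of the equations in $U$ contain at most $\sum_xc_x+12\epsilon M$
dissenting ports.

The equations in $U$ have $N|U|\ge(\frac12-\epsilon)M$ triples, and each of them
is violated or contains a dissenting port. So the number of violated triples is
at least $(\frac12-13\epsilon)M-\sum_xc_x$. \qed
\end{proof}

\section{TSP}

\subsection{Construction}\label{sec:construction}

We encode $I_2$ in a weighted graph $G$ with forced edges, whose vertices we
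call \emph{cities} (see Figure \ref{fig:gadgets}).
\begin{itemize}
\item For every wheel vertex $v$ there are two cities $v^0,v^1$, joined by two
parallel forced edges of weight $1$.
\item For every rim edge or spoke $e=uv$ there is an edge of weight $1$ between
$u^{\sigma(e)}$ and $v^{\sigma(e)}$. We call it the \emph{wire} of $e$.
\item For every contact $v$, with port $e$, there is a third city $v^*$. It is
joined to $v^{\sigma(e)}$ by a forced edge of weight $\frac12$, the \emph{stub}
of $e$.
\item For every triple, with contacts $u_1,u_2,u_3$, the cities
$u_1^*,u_2^*,u_3^*$ are pairwise joined by \emph{triangle edges} of weight $2$.
\item There is one more city $h$, the \emph{hub}. It is joined to every $v^*$ by
a \emph{hub edge} of weight $2$.
\end{itemize}
Wires, triangle edges and hub edges are not forced. The \emph{gadget} of a wheel
vertex $v$ consists of $v^0$, $v^1$ and, if $v$ is a contact, $v^*$. The graph
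$G$ is connected. By Lemma \ref{lem:signs}, each of $v^0$ and $v^1$ is incident
to exactly two edges that are wires or stubs.

\begin{figure}[t]
\centering
\begin{tikzpicture}[c/.style={circle,fill,inner sep=1.5pt},
                    f/.style={dashed,thick},font=\small]
\node[c,label=above:$v^0$] (a) at (0,0.7) {};
\node[c,label=below:$v^1$] (b) at (0,-0.7) {};
\draw[f] (a) to[bend left=35] (b);
\draw[f] (a) to[bend right=35] (b);
\draw (-1,0.7)--(a)--(1,0.7);
\draw (-1,-0.7)--(b)--(1,-0.7);
\node[c,label=above:$u_1^0$] (p) at (4,0.7) {};
\node[c,label=below:$u_1^1$] (q) at (4,-0.7) {};
\draw[f] (p) to[bend left=35] (q);
\draw[f] (p) to[bend right=35] (q);
\draw (3,0.7)--(p);
\draw (3,-0.7)--(q)--(5,-0.7);
\node[c,label=above:$u_1^*$] (m) at (5.4,0.7) {};
\draw[f] (p)--node[above]{$\frac12$}(m);
\node[c,label=right:$u_2^*$] (u) at (7.6,1.4) {};
\node[c,label=right:$u_3^*$] (w) at (7.6,0) {};
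\draw (m)--node[above]{$2$}(u);
\draw (u)--node[right]{$2$}(w);
\draw (w)--node[below]{$2$}(m);
\node[c,label=below:$h$] (h) at (6.2,-0.7) {};
\draw (m)--node[left]{$2$}(h);
\end{tikzpicture}
\caption{Left: the gadget of a checker. Right: the gadget of a contact whose
port has sign $0$, with its triangle and its hub edge. Dashed edges are forced,
and edges without a number have weight $1$.}
\label{fig:gadgets}
\end{figure}

The correspondence between tours and labelings is as follows. For an edge $e$ of
a wheel, let $t(e)\in\{0,1\}$ be the parity of the number of times its wire or
stub is used. The label of $e$ will be $t(e)\oplus\sigma(e)$. Our choice of
signs has three consequences.
\begin{enumerate}
\item[(S1)] The labeling is even at $v$ if and only if an even number of the
edges at $v$ have $t=1$.
\item[(S2)] The vertex $v$ is not mixed if and only if its two edges of one sign
have $t=1$ and its two edges of the other sign have $t=0$.
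\item[(S3)] A triple is violated if and only if an odd number of its ports have
$t=1$.
\end{enumerate}
Checkers will cost $3$ and contacts will cost $4$, so we define
\[
C=3\cdot\tfrac92M+4\cdot3M=\tfrac{51}{2}M .
\]

\subsection{From Assignment to Tour}

\begin{lemma}\label{lem:easy}
If some assignment violates $k$ equations of $I_1$, then $G$ has a tour that
uses all forced edges and costs at most $C+Nk+20\epsilon M$.
\end{lemma}

\begin{proof}
Let $a$ be the assignment. Say that an edge $e$ of $W_x$ is \emph{on} if
$a_x\oplus\sigma(e)=1$. Select every forced edge of weight $1$ once, and select
the wire of every rim edge or spoke that is on once. Select a stub once if its
port is on, and twice otherwise. In every triple with at least two ports that
are on, select the triangle edge between two such ports. By (S3), in exactly
$Nk$ triples one port that is on is left over, and we select its hub edge.

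At every wheel vertex the two edges of one sign are on and the other two are
not, so all cities $v^0,v^1$ have even degree. Every city $v^*$ has degree two.
The hub then has even degree too, because the sum of all degrees is even.

To compute the cost, split the weight of each wire and each triangle edge
equally between its two gadgets. Give $1$ from each hub edge to its gadget,
which leaves $Nk$ to be added at the end. A checker pays $2$ for its forced
edges and $1$ for two wires. A contact whose port is not on pays the same, plus
$1$ for its stub. A contact whose port is on pays $2$ for its forced edges of
weight $1$, then $\frac12$ for one wire, $\frac12$ for its stub and $1$ for a
triangle edge or hub edge. The total is $C+Nk$.

It remains to make the selection connected. Every gadget is connected by its
forced edges, and exactly two selected edges leave it. So a component that does
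not contain the hub is a cycle of gadgets. Replacing each triangle edge by the
path through the vertex of its triple turns these components into cycles of
$H$. They are vertex-disjoint, since each triple has at most one selected
triangle edge. By Lemma \ref{lem:cycles} there are at most $5\epsilon M$ of
them. As $G$ is connected and has weights at most $2$, we can repeatedly merge
two components by adding two copies of an edge, at a cost of at most $4$ each
time. \qed
\end{proof}

\subsection{From Tour to Assignment}

For the converse, the only difficulty is a gadget that the tour reaches just by
going back and forth along wires. Such a gadget must be charged both halves of a
doubled wire, and we must make sure that no wire is charged twice. A spanning
tree takes care of this.

\begin{lemma}\label{lem:hard}
If $G$ has a tour $T$ that uses all forced edges, then $I_2$ has a solution of
cost at most $w(T)-C$.
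\end{lemma}

\begin{proof}
Define $t$ from $T$ as above, and label each wheel edge $e$ by
$t(e)\oplus\sigma(e)$. The edges of $G$ that leave $\{v^0,v^1\}$ are the wires
and stubs of the four edges at $v$. Hence the number $r_v$ of edges at $v$ with
$t=1$ is even, and by (S1) the labeling is a solution of $I_2$.

Call a gadget \emph{idle} if every edge of $T$ that leaves it is a wire of even
multiplicity. Contract each gadget to a point, and choose a spanning tree of the
contracted tour, rooted at the hub. The edge from an idle gadget to its parent
is a wire of positive even multiplicity, and different gadgets have different
parent edges. So the wires of even multiplicity contribute to $w(T)$ at least
twice the number of idle gadgets.

We charge the gadget of each wheel vertex $v$ with
\begin{itemize}
\item the cost in $T$ of its forced edges, including its stub if it has one;
\item $\frac12$ for each incident wire of odd multiplicity;
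\item $1$ for each copy of a triangle edge or hub edge incident to $v^*$;
\item $2$ if it is idle.
\end{itemize}
The sum of the charges is at most $w(T)-q$, where $q$ is the number of copies of
hub edges in $T$. Let $\beta_v=1$ for a contact and $\beta_v=0$ for a checker.
We claim that $v$ is charged at least $3+\beta_v$, and at least $4+\beta_v$ if
it is mixed.

First consider a contact $v$ with port $e$. If $t(e)=0$, the stub is used at
least twice and costs at least $1$. If $t(e)=1$, the stub costs at least
$\frac12$, and $T$ must use a triangle edge or hub edge at $v^*$, which adds
$1$. In both cases we have found a charge of $1+t(e)/2$. Adding the two forced
edges of weight $1$ and the wires, every wheel vertex $v$ is charged at least
\begin{equation}\label{eq:charge}
2+\beta_v+r_v/2 .
\end{equation}
We now distinguish the three values of $r_v$.

If $r_v=4$, then (\ref{eq:charge}) is already $4+\beta_v$.

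If $r_v=2$, then (\ref{eq:charge}) is $3+\beta_v$, which suffices unless $v$ is
mixed. If it is mixed, then by (S2) exactly one edge of each sign has $t=1$.
Since $v^0$ has even degree, the two forced edges between $v^0$ and $v^1$ are
used an odd number of times in total, and thus at least three times. This adds
$1$ to (\ref{eq:charge}).

If $r_v=0$, then (\ref{eq:charge}) is $2+\beta_v$. If the gadget is idle, it is
charged $2$ more. Otherwise $v$ is a contact and $T$ uses a triangle edge or hub
edge at $v^*$. The stub has even multiplicity, so $T$ has at least two copies of
such edges at $v^*$. They were not counted in (\ref{eq:charge}), and they add
$2$.

This proves the claim. Summing over $v$, we get $w(T)\ge C+c+q$, where $c$ is
the number of mixed vertices.

Finally, consider a violated triple with contacts $u_1,u_2,u_3$. Only stubs and
hub edges leave the set $\{u_1^*,u_2^*,u_3^*\}$. By (S3) its stubs are used an
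odd number of times in total, so $T$ uses one of its hub edges. Hence $q$ is at
least the number of violated triples, and the lemma follows. \qed
\end{proof}

\begin{proof}[Theorem \ref{thm:main}]
The set $F$ of forced edges has weight $2\cdot\frac{15}2M+\frac12\cdot3M=\frac{33}2M$.
Take $p=\lceil33/\epsilon\rceil$. For fixed $\epsilon$, the graph $G_p$ is built
from $I_1$ in deterministic polynomial time. In the yes case, Lemmata
\ref{lem:forced} and \ref{lem:easy} give
\[
\opt(G_p)\le(\tfrac{51}2+21\epsilon)M .
\]
In the no case, Lemmata \ref{lem:forced}, \ref{lem:csp} and \ref{lem:hard} give
\[
\opt(G_p)\ge C+(\tfrac12-13\epsilon)M-\epsilon M=(26-14\epsilon)M .
\]
For small enough $\epsilon$ the ratio of these bounds exceeds
$\frac{52}{51}-\delta$, and the result follows from Theorem \ref{thm:hastad}.
\qed
\end{proof}

\section{Conclusions}

We have shown that metric TSP is NP-hard to approximate within any factor below
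$\frac{52}{51}$. This does not determine the approximation threshold, and it
remains far from $\frac43$, the conjectured integrality gap of the subtour
relaxation.

Our analysis is tight for the instances that we build. Every tour of $G$ that
uses the forced edges costs at least $\frac{51}2M$. On the other hand, some
assignment always satisfies half of the equations, so by Lemma \ref{lem:easy}
there is always such a tour of cost at most $(26+20\epsilon)M$. Better
amplifiers would help, but only up to a point. If Theorem \ref{thm:amp} held for
a connected graph with $\kappa$ checkers per contact in place of $\frac32$, the
same gadgets would give the bound $1+\frac1{18\kappa+24}$, which never exceeds
$\frac{25}{24}$. A substantially larger bound will therefore need different
gadgets as well.

Lemma \ref{lem:spread} and the grouping of occurrences into bundles do not refer
to tours. It would be interesting to see whether amplifiers for half of the
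occurrences also improve the bounds for other problems whose hardness rests on
amplifiers, such as TSP with distances one and two and CSPs with bounded
occurrences.

\end{document}
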